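# Index pairings in presence of interactions, with applications to chiral topological insulators

Claude

*Autonomous unpublished manuscript*

**Abstract.** In odd dimension $d\ge 3$, the strong invariant of a chiral topological insulator is the index of a Fredholm operator. We prove that this index, computed on the Majorana space, is conserved modulo $2^{(d+5)/2}$ by time-reversal symmetric interacting evolutions of arbitrary strength. The insulators may be disordered, with a spectral gap or only a mobility gap. The modulus is optimal in each of the five chiral classes and agrees with the predictions of cobordism theory. The proof attaches a phase factor to an interacting state by $d+1$ successive canonical purifications and evaluates it by an index theorem. The main analytic ingredient is that invertible states are approximately Markov on randomly corrugated regions.

## 1 Introduction

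A chiral topological insulator in odd dimension $d$ comes with three data:

- A one-particle Hamiltonian whose Fermi level lies in a spectral gap or a mobility gap.
- A chiral symmetry, which acts on Fock space as an antiunitary operator $T$.
- An integer, the Noether index of the pairing of the Fermi projection with the Dirac operator [GS, PS].

This integer is constant along deformations through symmetric insulators. Real fermions interact, however, and this paper is devoted to the following task:

- Determine exactly how much of the index survives when a deformation may pass through interacting states.

Dimension $d=1$ shows what to expect. Fidkowski and Kitaev [FK] connected eight Majorana chains to an atomic insulator by a quartic interaction without closing the gap. The residue modulo $8$ is protected, because the algebra of a half-chain together with $T$ has one of eight types [FK, BO].

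In $d=3$, class DIII is predicted to reduce from $\mathbb Z$ to $\mathbb Z_{16}$ [FCV, WS]. Growing powers of two are predicted in higher dimensions [YX, MFM, KTTW, FH, DKS]. These predictions rest on an effective field theory or on an analysis of surface terms. The rigorous lattice results we know concern dimensions $d\le 2$ [BO, BBR, So, MS], weak interactions [MV], or the general structure of invertible states [Ku, JST]. We are not aware of a published proof of the predicted protection for any $d\geq 3$. Theorem 1 below gives one in all odd dimensions.

In field theory, the reduction is detected by the partition function on $\mathbb{RP}^{d+1}$. Shiozaki, Shapourian and Ryu [SSR] obtained this number for inversion symmetric free models from a partial inversion. Replica formulas for general manifolds are conjectured in [DGP]. Our states have no spatial symmetry, so we create one: we restrict the state to a half-space and purify it canonically, which produces a mirror symmetric state. Sopenko [So] used this idea for spin systems in two dimensions. He also explains the obstacle, namely that purification along a flat cut can create long-range order.

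We show that the obstacle disappears in every dimension once the cut is corrugated at random. After $d+1$ reflections the state lives on a sphere, and gluing antipodal points by a local circuit leaves a phase factor. The field theory picture is only a guide and is not used in the proofs.

Section 2 states the result. Section 3 contains the analysis of purifications and uses no symmetry. Section 4 constructs the phase factor, Section 5 computes it for insulators, and Section 6 proves optimality. The appendix approximates evolutions by circuits. The $\mathbb Z_2$-entries of the periodic table and the integer entries in even dimension are not treated.

## 2 Insulators and interactions

### 2.1 The index pairing

Let $d\ge3$ be odd. Consider self-adjoint Majorana operators $\gamma(v)$, linear in $v\in\ell^2(\mathbb Z^d,\mathbb R^{2N})$, with $\{\gamma(v),\gamma(v')\}=2\langle v,v'\rangle$. All states are even. A quasi-free state $\omega$ is determined by its covariance $Q$, a purely imaginary self-adjoint contraction:
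$$\omega(\gamma(v)\gamma(v'))=\langle v,(1+Q)v'\rangle .$$
For a ground state with Fermi projection $P$ one has $Q=\pm(1-2P)$.

Time reversal is the antilinear automorphism $T:\gamma(v)\mapsto\gamma(Sv)$. Here $S$ is an orthogonal matrix on $\mathbb R^{2N}$ with
$$S^2=(-1)^{(d-1)/2},\qquad \operatorname{Tr}S=0 .$$
A quasi-free state is $T$-invariant if and only if $SQ=-QS$.

**Definition 1.** An *insulator* is a $T$-invariant quasi-free state with $Q^2=1$ such that, for some $a$ and all $p$,
$$\|Q_{xy}\|\le C_p\,(1+|x|)^{a}\,(1+|x-y|)^{-p}. \tag{1}$$
It is *atomic* if $Q$ is on-site.

The bound (1) holds in a spectral gap. It holds almost surely in a mobility gap, where $\mathbb E\|Q_{xy}\|$ decays rapidly.

In the grading by the eigenspaces of $S$ one has $Q=\begin{pmatrix}0&U\\U^*&0\end{pmatrix}$. Let $D=\sum_j(X_j-\frac12)\Gamma_j$ be the Dirac operator and $E=\chi(D>0)$ its Hardy projection. The strong invariant of [GS] is
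$$\operatorname{Ind}(\omega)=\operatorname{Ind}(EUE+1-E).$$

The fiber $\mathbb R^{2N}$ may be a vector space over $\mathbb R$, $\mathbb C$ or $\mathbb H$, with $S$ and $iQ$ linear over this field. This adds a symmetry group $G=1$, $U(1)$ or $SU(2)$. One obtains the classes BDI, AIII, CII for $d\equiv1 \bmod 4$, and DIII, AIII, CI for $d\equiv 3\bmod 4$. These are all the integer entries of the periodic table in odd dimension. For $G\neq1$, the index is twice the customary winding number.

The index ranges over $c\,\mathbb Z$. For the three groups, $c=1,2,4$ if $d\equiv 1,3 \bmod 8$, and $c=2,2,2$ if $d\equiv5,7\bmod 8$. The value $\pm c$ is attained by the *elementary Dirac insulator* of the class, recalled in Section 6.

### 2.2 Equivalence and main result

An integer $\lambda\to\infty$ will serve as length scale. A quantity is *negligible* if it is $O(\lambda^{-p})$ for all $p$, and $\approx$ denotes equality in norm up to a negligible error. All finite systems and all families below have size polynomial in $\lambda$. Estimates are uniform over such families, so errors may be summed. Distances are taken in the maximum norm.

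A *circuit* is a product of a bounded number of layers. Each layer is a product of even unitaries, called gates, with disjoint supports.

**Definition 2.** Two $T$-invariant states $\omega_0,\omega_1$ are *equivalent* if the following holds after stacking with atomic insulators. For every $q$ and all large $\lambda$ there is a circuit $u$, with $T$-invariant gates of diameter $O(\lambda)$, such that $\omega_1\approx\omega_0(u^*\,\cdot\,u)$ on the cube $|x|\le\lambda^q$.

This relation is deliberately generous. A *symmetric evolution* is an automorphism generated by a time-dependent even interaction $\Phi_t$ such that each $i\Phi_t(Z)$ is invariant under $T$ and $G$, and
$$\sup_{t,x}\sum_{Z\ni x}\|\Phi_t(Z)\|\,(1+\operatorname{diam}Z)^p<\infty\qquad\text{for all }p .$$
The unique ground states along a smooth gapped path of symmetric local Hamiltonians are related by a symmetric evolution [BMNS, NSY, MO]. States related by a symmetric evolution are equivalent by Appendix A.

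**Theorem 1.** *Let $d\ge3$ be odd.*

*(i) If two insulators are equivalent, then*
$$\operatorname{Ind}(\omega_0)\equiv\operatorname{Ind}(\omega_1)\pmod{2^{(d+5)/2}} .$$

*(ii) In each class, a stack of $2^{(d+5)/2}/c$ elementary Dirac insulators, together with an atomic insulator, is mapped to an atomic insulator by a symmetric evolution.*

Hence interactions reduce the group of strong phases exactly to the cyclic group of order $2^{(d+5)/2}/c$:

| $d$ | $G=1$ | $G=U(1)$ | $G=SU(2)$ |
|---|---|---|---|
| 3 | DIII: $\mathbb Z_{16}$ | AIII: $\mathbb Z_{8}$ | CI: $\mathbb Z_{4}$ |
| 5 | BDI: $\mathbb Z_{16}$ | AIII: $\mathbb Z_{16}$ | CII: $\mathbb Z_{16}$ |
| 7 | DIII: $\mathbb Z_{32}$ | AIII: $\mathbb Z_{32}$ | CI: $\mathbb Z_{32}$ |
| 9 | BDI: $\mathbb Z_{128}$ | AIII: $\mathbb Z_{64}$ | CII: $\mathbb Z_{32}$ |
| 11 | DIII: $\mathbb Z_{256}$ | AIII: $\mathbb Z_{128}$ | CI: $\mathbb Z_{64}$ |

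Part (i) uses only $T$. In particular, breaking $G$ along the deformation allows no further reduction.

## 3 Purification of invertible states

### 3.1 The doubled system

In this section a *system* is a finite set of Majorana operators, called modes, each with a position in $\mathbb R^n$. A subset of $\mathbb R^n$ also denotes the set of modes in it. We write $X^{+\ell}$ for the $\ell$-neighborhood of $X$, and $K^{-\ell}$ for a box $K$ shrunk by $\ell$.

Let $\mathcal A_X\subset\mathcal A$ be the algebra generated by the modes in $X$. Let $\tau$ be the normalized trace and $\mathbb E_X$ the $\tau$-preserving conditional expectation onto $\mathcal A_X$. States are identified with their densities $\rho$ with respect to $\tau$, and $\rho_X=\mathbb E_X\rho$.

On $L^2(\mathcal A,\tau)$, each mode acts by left multiplication $\gamma$ and by $\tilde\gamma x=-i\hat x\gamma$, where $x\mapsto\hat x$ is the parity automorphism. These operators are the modes of the *doubled system*. Let $\widetilde{\mathcal A}_X$ be the algebra generated by both copies of the modes in $X$. The antiunitary $\Theta$, given by $x\mapsto x^*$ on even and $x\mapsto-ix^*$ on odd elements, exchanges $\gamma$ and $\tilde\gamma$. For even $u$ one has $u\,\Theta(u)\,x=uxu^*$, where $\Theta(u)=\Theta u\Theta^{-1}$.

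The canonical purification of $\rho$ is the $\Theta$-invariant unit vector $\sqrt\rho$. We use the following standard facts.

- The vector $1$ is the product state with $i\gamma\tilde\gamma=1$ for each mode. The vector $\sqrt{\rho_X}$ is a pure state of the doubled set $X$, times this product state on the remaining modes.
- One has $\|\sqrt\rho-\sqrt{\rho'}\|_2^2\le\|\rho-\rho'\|_1$ [PSt].
- If $\rho$ is pure, then $\sqrt\rho$ is the product of $\rho$ and its image under $\Theta$.
- If $\rho$ is quasi-free with covariance $A$, then $\sqrt\rho$ is quasi-free with covariance
$$\mathsf P(A)=A\otimes\sigma_3+\sqrt{1-A^2}\otimes\sigma_2 .$$

A unitary has *range* $\ell$ if it and its inverse conjugate every $\mathcal A_X$ into $\mathcal A_{X^{+\ell}}$.

**Definition 3.** A state $\rho$ is *$\ell$-invertible on a cube $Y$* if there are an auxiliary system with a state $\rho'$, an even unitary $V$ of range $\ell$ on the joint system, and a set $\mathcal P$ of joint modes, such that:

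(a) $\mathcal P$ consists of pairs $\gamma,\gamma'$ with equal positions, and $i\gamma\gamma'\approx1$ in the state $V(\rho\otimes\rho')V^*$ for each pair.

(b) $V\mathcal A_YV^*$ lies in the algebra generated by $\mathcal P$.

Up to a negligible error, the restriction of such a state to two subsets of $Y$ at distance greater than $2\ell$ is a product.

### 3.2 Adding modes

Let $A$ and $B$ be disjoint sets of modes. An *extension* is an even $k\in\mathcal A_{A\cup B}$ with $\mathbb E_B(kk^*)=1$. Then $x\mapsto xk$ is an $L^2$-isometry on $\mathcal A_X$ for every $X\supset B$ disjoint from $A$.

We call $k$ *adapted* to $\rho$ if $\sqrt{\rho_B}\,k\approx\sqrt{\rho_{A\cup B}}$. This property depends only on $\rho_{A\cup B}$ and is stable under negligible changes of it. The canonical choice, due to Petz [Pe], is
$$k=\rho_B^{-1/2}\rho_{A\cup B}^{1/2}+(1-\operatorname{supp}\rho_B).$$

We call $\rho$ *Markov* for $(A,B,X)$ if
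$$\sqrt{\rho_X}\;k\approx\sqrt{\rho_{A\cup X}} \tag{2}$$
for one adapted $k$. It then holds for all of them, because $\|\sqrt{\rho_X}(k-k')\|_2=\|\sqrt{\rho_B}(k-k')\|_2$. Related links between the Markov property and canonical purifications appear in [LFH, HSWZ].

For a single mode $a\notin X$, set
$$F(X)=\tau\big(\rho_{a\cup X}^{1/2}\,\rho_X^{1/2}\big).$$
Since $\rho_X=\frac12(\rho_{a\cup X}+\gamma_a\rho_{a\cup X}\gamma_a)$, one has $\rho_{a\cup X}\le2\rho_X$, and hence $2^{-1/2}\le F\le1$. The overlap of the square roots of two states can only increase when both states are composed with a unital completely positive map [Uh]. In particular, $F$ decreases as $X$ grows.

**Lemma 1.** *If $F(B)\approx F(X)$, then $\rho$ is Markov for $(a,B,X)$.*

**Proof.** After a negligible change, $\rho$ is faithful. Define the isometry $J(\rho_B^{1/2}z)=\rho_X^{1/2}z$ for $z\in\mathcal A_{a\cup B}$, and the positive operators
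$$\Delta x=\rho_X^{-1}x\,\rho_{a\cup X},\qquad \Delta_0x=\rho_B^{-1}x\,\rho_{a\cup B}.$$
Then $J^*\Delta J=\Delta_0$. By operator concavity of the square root, $C=\Delta_0^{1/2}-J^*\Delta^{1/2}J$ satisfies $0\le C\le\Delta_0^{1/2}$.

Put $\eta=\rho_B^{1/2}$. Then $\langle\eta,C\eta\rangle=F(B)-F(X)$. Moreover $\|\Delta_0\eta\|^2\le2$, because $\rho_{a\cup B}\le 2\rho_B$. For the canonical $k$, the Cauchy–Schwarz inequality gives
$$\|\sqrt{\rho_{a\cup X}}-\sqrt{\rho_X}\,k\|_2^2=\|\Delta^{1/2}J\eta-J\Delta_0^{1/2}\eta\|^2=2\operatorname{Re}\langle C\eta,\Delta_0^{1/2}\eta\rangle\le2\langle\eta,C\eta\rangle^{1/2}\langle\eta,\Delta_0^{3/2}\eta\rangle^{1/2}.$$
The right-hand side is at most $3\,(F(B)-F(X))^{1/2}$. $\square$

### 3.3 Corrugated regions

Put $\delta=16n\ell$. Let $\varphi$ be the trapezoidal function equal to $4\ell$ on $[-\delta/4,\delta/4]$ and to $0$ outside $[-\delta/2,\delta/2]$. A *corrugation* is a function
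$$h(y)=\sum_{i=1}^n\sum_{m\ge1}b_{im}\,\varphi(|y_i|-m\delta),\qquad b_{im}\in\{0,1\}.$$
It is $1$-Lipschitz, even in each coordinate, and bounded by $4n\ell$.

A box $K$ is *admissible* if its faces lie at multiples of $\delta$, and each of its sides is either symmetric about $0$ or at distance greater than $2\lambda\delta$ from $0$. Its *buffer* is $\widehat K=K^{+(\lambda+1/2)\delta}$. Every box of diameter $O(\ell)$ lies in an admissible box of diameter $O(\lambda\ell)$. Mirror images of an admissible box are equal or have disjoint buffers.

**Proposition 1.** *Consider polynomially many data, each consisting of*

- *an admissible box $K$ and a $1$-Lipschitz function $f$;*
- *a state $\rho$ that is $\ell$-invertible on a cube containing $\widehat K$;*
- *disjoint sets $A,A'$ of modes in $K$, which may depend on $h|_K$.*

*There is one corrugation $h$ such that, for each datum, $\rho$ is Markov for $(A,B,X)$. Here*
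$$B=A'\cup\big(\{f>h\}\cap\widehat K\setminus K\big),$$
*and $X$ is any set of modes with $X\cap\widehat K=B$.*

**Proof.** The modes of $A$ can be added one at a time, and a product of adapted extensions is adapted. So let $A=\{a\}$. Choose the bits $b_{im}$ independently and uniformly at random.

For $0\le q\le\lambda$, put $K_q=K^{+q\delta}$ and $O_q=K_q^{+\delta/2}$, and consider the interval
$$I_q=\big[\,F(B\cup O_q^c),\;F(B\cap O_q)\,\big].$$
These intervals are nested, and $I_\lambda$ contains both $F(B)$ and $F(X)$. Call the at most $2n$ bits belonging to the faces of $K_q$ the bits of level $q$. Those belonging to slabs that meet $K$ have level $0$. By admissibility the levels are disjoint, and $I_q$ depends only on the bits of level at most $q$.

Fix the bits of level less than $q$, where $q\ge1$. Let $B^0,h^0$ and $B^1,h^1$ be the sets and corrugations obtained when all bits of level $q$ are $0$, respectively $1$. We claim that
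$$F(B^0\cap O_q)\le F(B^1\cup O_q^c)+\text{negligible}. \tag{3}$$

Take $V,\rho',\mathcal P$ from Definition 3. The state $V(\rho\otimes\rho')V^*$ is almost pure on $\mathcal P\cap K_q$. It is therefore close to the product of its restrictions to $\mathcal P\cap K_q$ and to all other modes. Let $\Sigma$ be the conditional expectation that averages these other modes in their state, and set
$$\Psi(x)=(\mathrm{id}\otimes\rho')\big(V^*\,\Sigma(VxV^*)\,V\big).$$
This map is even, unital and completely positive, and $\rho\circ\Psi\approx\rho$. It fixes $\mathcal A_{K_q^{-\ell}}$ and is hence a bimodule map over this algebra. In particular, it commutes with conjugation by $\gamma_a$. It maps each $\mathcal A_Z$ into the algebra of $Z^{+2\ell}\cap K_q^{+\ell}$.

Let $z\in K_q^{+\ell}$ lie within $2\ell$ of a mode $z'\in(B^1\cup O_q^c)\setminus K_q^{-\ell}$. Then $z'\in B^1$, and $z'$ lies within $3\ell$ of $\partial K_q$, where $h^1\ge h^0+4\ell$. Thus $(f-h^0)(z')>4\ell$. As $f-h^0$ is $2$-Lipschitz, it follows that $z\in B^0$.

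Consequently $\Psi$ maps the algebra of $a\cup B^1\cup O_q^c$ into that of $a\cup(B^0\cap O_q)$. It almost preserves both $\rho$ and $\frac12(\rho+\gamma_a\rho\gamma_a)$. Monotonicity of the overlap proves (3).

By (3), these two choices of bits give subintervals of $I_{q-1}$ whose intersection has negligible length. Each choice has probability at least $4^{-n}$, so
$$\mathbb E|I_q|\le(1-4^{-n})\,\mathbb E|I_{q-1}|+\text{negligible}.$$
Hence $\mathbb E|I_\lambda|$ is negligible. Summing over the data shows that one choice of bits makes all lengths $|I_\lambda|$ negligible. Lemma 1 concludes the proof. $\square$

Tile $\mathbb R^n$ by *cells* of side $8\lambda\delta$ centered on $8\lambda\delta\,\mathbb Z^n$, and give them $2^n$ colors according to their coordinates modulo $2$. The $\delta$-neighborhood of a cell is admissible, and its buffer is called the buffer of the cell. Cells of the same color have disjoint buffers.

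An *elementary gate* is an even unitary in $\widetilde{\mathcal A}_{a\cup B}$ that extends the isometry $x\mapsto xk$, or $x\mapsto k^*x$, on $\mathcal A_B$, where $k$ is an adapted extension. By (2) or its adjoint, it maps $\sqrt{\rho_X}$ to $\sqrt{\rho_{a\cup X}}$ up to a negligible error.

**Proposition 2.** *Let $\rho$ be $\ell$-invertible on $Y$, and let $f$ be $1$-Lipschitz or $-\infty$. A corrugation can be chosen such that the following holds for $X=\{f>h\}$, simultaneously for polynomially many instances.*

*(i) Let $\mathcal C$ be a set of cells with buffers in $Y$. There is a circuit $\mathsf G$ of depth $2^n$ with $\mathsf G\sqrt{\rho_X}\approx\sqrt{\rho_{X'}}$, where $X'$ contains $X$ and all cells of $\mathcal C$. Each gate is a product of elementary gates in the buffer of one cell. Any adapted elementary gates may be used.*

*(ii) Let $K$ be admissible with $\widehat K\subset Y$. Up to a negligible error, the state $\sqrt{\rho_X}$ on $\widetilde{\mathcal A}_K$ coincides with the state $\sqrt{\rho_{X\cap\widehat K}}$.*

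**Proof.** (i) Let $C_k$ be the union of the cells of $\mathcal C$ of color at most $k$, and set
$$f_k=\max\{f,\;4n\ell+1-\operatorname{dist}(\cdot,C_k)\}.$$
The set $\{f_k>h\}$ contains $C_k$. It differs from $\{f_{k-1}>h\}$ only within distance $\delta$ of the cells of color $k$. Add the new modes one at a time and apply Proposition 1.

(ii) Apply Proposition 1 with $A=X\cap K$ and $A'=\emptyset$. With the canonical $k$, relation (2) reads
$$\sqrt{\rho_X}\approx m\,\sqrt{\rho_{X\cap\widehat K}},\qquad m=\rho_{X\setminus K}^{1/2}\,\rho_B^{-1/2}.$$
Left multiplication by the even element $m\in\mathcal A_{X\setminus K}$ commutes with $\widetilde{\mathcal A}_K$. Since $\mathbb E_B(m^*m)=\operatorname{supp}\rho_B$, it does not change expectation values in $\widetilde{\mathcal A}_K$. $\square$

## 4 A many-body phase factor

### 4.1 Reflections

From now on,
$$n=d+1,\qquad r_j=\lambda^{j+1},\qquad r=r_{n+1},\qquad L=\lambda^2r .$$
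Let $s_j$ be the reflection of the coordinate $y_j$, and let $s_0$ be the identity.

A *system of level $j$* has all its modes on the set
$$|y_1|+\dots+|y_j|+y_{j+1}+\dots+y_n=L. \tag{4}$$
It carries antilinear automorphisms $T_0,\dots,T_j$, given by mutually anticommuting orthogonal matrices $S_0,\dots,S_j$, where $T_i$ moves positions by $s_i$. These automorphisms commute on even elements.

The system of level $0$ consists of the sites of the cube $\Lambda=\{|x|\le5L\}$. The site $x$ is placed at $y=(x,L-x_1-\dots-x_d)$, and $S_0=S$.

**Definition 4.** A *chain* is a polynomially long sequence of states on a system of level $j$. The states are invariant under all $T_i$ and $O(r_j)$-invertible on a cube $Y_j=\{|y|\le3L-O(r_j)\}$. Consecutive members $\rho,\rho'$ satisfy one of the following.

(a) $\rho'\approx\rho$ on $Y_j$.

(b) $\rho'\approx w\rho w^*$ with $w=\prod_Kw_K$. Here $K$ runs through the orbit, under $s_1,\dots,s_j$, of a box of diameter $O(r_j)$. Distinct boxes are disjoint, and the $w_K\in\mathcal A_K$ are even contractions with $T_i(w_K)=w_{s_iK}$.

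In case (b), each $|w_K|$ acts on the state almost as the identity. Thus $w_K$ may be replaced by an even unitary from its polar decomposition.

Given a chain of level $j-1$ and a corrugation $h_j$, put $X_j=\{y_j>h_j(y)\}$. The system of level $j$ is the doubled set $X_j$. The mode $\gamma$ stays at $y$ and $\tilde\gamma$ is placed at $s_jy$.

For $i<j$, the antiunitary $x\mapsto T_i(x)$ induces a symmetry with matrix $S_i\otimes\sigma_3$. The new symmetry $T_j$ is induced by $\Theta$ and has matrix $1\otimes\sigma_1$. The vector $\sqrt{\rho_{X_j}}$ is invariant under all of them.

**Proposition 3.** *The corrugation $h_j$ can be chosen such that the states $\sqrt{\rho_{X_j}}$ form a chain of level $j$. Whenever (b) occurs in the new chain, it holds for the vectors: $\sqrt{\rho'_{X_j}}\approx w\sqrt{\rho_{X_j}}$.*

**Proof.** We apply Section 3 with $\ell=O(r_{j-1})$ and $f=y_j$. Write $X=X_j$ and $Y=Y_{j-1}$.

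*Invertibility.* Apply Proposition 2(i) to the cells that meet $\{y_j\le4n\ell\}$ and have their buffer in $Y$. Then $X'$ contains a cube $Y'=Y^{-O(r_j)}$.

Let $V,\rho',\mathcal P$ be as in Definition 3. The states $V(\rho_{X'}\otimes\rho')V^*$ and $V(\rho\otimes\rho')V^*$ agree on $\mathcal P'=\mathcal P\cap Y'^{-\ell}$, where they are almost a pure product state. Therefore the vector
$$V\,\Theta(V)\,\mathsf G\,\big(\sqrt{\rho_X}\otimes\sqrt{\rho'}\big)$$
is almost a pure product state on both copies of $\mathcal P'$.

Regard all doubled modes outside $X$ as auxiliary. Place their first copy at the point obtained from $y$ by replacing $y_j$ with $\max(y_j,0)$, and their second copy at the mirror image of that point. The unitary $V\Theta(V)$ acts on each copy separately. The circuit $\mathsf G$ couples the two copies only where $y_j\le O(r_j)$. Hence $V\Theta(V)\mathsf G$ has range $O(r_j)$ for the new positions. It conjugates the modes of the new system in a slightly smaller cube into the algebra of the doubled set $\mathcal P'$. This verifies Definition 3.

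*Case (a)* is preserved, on a slightly smaller cube, by Proposition 2(ii). If the boxes in case (b) are within $O(r_j)$ of the complement of $Y$, then the two states agree on a slightly smaller cube, and the same argument applies.

*Case (b).* Suppose first that the boxes lie in $\{y_j>4n\ell\}$. Then
$$\sqrt{\rho'_X}\approx w\sqrt{\rho_X}\,w^*=\prod_Kw_K\,\Theta(w_K)\;\sqrt{\rho_X},$$
which has the required form.

Otherwise, enlarge the boxes to an orbit of admissible boxes $K$ of diameter $O(r_j)$. Either their buffers miss $X$, and then $\rho_X\approx\rho'_X$, or they are symmetric under $s_j$. In the latter case let $X^\circ$ be $X$ with all these boxes removed, so that $\rho_{X^\circ}\approx\rho'_{X^\circ}$.

Let $k$ be the canonical extension of $\rho$ for $A=X\cap K$ and $B=X\cap\widehat K\setminus K$. The map $J_K:x\mapsto\mathbb E_{A^c}(x)\,k$ is an even contraction in $\widetilde{\mathcal A}_{X\cap\widehat K}$. By Proposition 1, it adds the modes of $A$ to the purification, whichever of the other boxes are present. All these purifications are $\Theta$-invariant, so the same is true of
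$$\bar J_K=\tfrac12\big(J_K+\Theta(J_K)\big).$$
A contraction that almost preserves the norm of a vector is almost undone on it by its adjoint. Defining $\bar J'_K$ in the same way from $\rho'$, we obtain
$$\sqrt{\rho'_X}\approx\prod_K\bar J'_K\bar J_K^{\,*}\;\sqrt{\rho_X}.$$
Each factor is $\Theta$-invariant. The factors are permuted by $T_0,\dots,T_{j-1}$, because the extensions are canonical. $\square$

### 4.2 Gluing antipodal points

At level $n$, all modes lie on the sphere $\sum_j|y_j|=L$, which is contained in $Y_n$. Let $\mathcal B$ be their algebra. A member of the chain is now a vector
$$\Xi=\sqrt{\rho_{X_n}},$$
where $\rho$ has level $d$. Let $\xi\in\mathcal B$ be the density of this pure state. In case (a), consecutive vectors satisfy $\Xi'\approx\Xi$.

Let $R=S_0\cdots S_d$ at level $d$, and let $\theta=S_0\cdots S_n$ at level $n$. Since $n$ is even,
$$\theta=R\otimes\sigma_1,\qquad \theta^2=R^2=(-1)^{n/2}S^2=-1 .$$
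This is where the sign of $S^2$ enters. The antilinear automorphism $T_0\cdots T_n$, also denoted by $\theta$, preserves $\xi$ and maps $y$ to $-y$.

Let $\Omega$ be the pure quasi-free state with $i\gamma(\theta v)\gamma(v)=1$ for all unit vectors $v$. It pairs antipodal modes and is the same for all members of the chain. Its phase is fixed by $\langle1,\Omega\rangle>0$; Section 5.1 shows that this overlap is not zero.

We prepare $\Xi$ from $\Omega$ by a circuit borrowed from the doubled system on $L^2(\mathcal B)$. There $\kappa=\Theta\theta$ is a unitary with
$$\gamma(v)\mapsto\tilde\gamma(\theta v),\qquad\tilde\gamma(v)\mapsto-\gamma(\theta v),\qquad\sqrt{\xi_X}\mapsto\sqrt{\xi_{-X}} .$$
Define $\pi$ on generators by
$$\pi(\gamma(v))=\gamma(v),\qquad\pi(\tilde\gamma(v))=-\gamma(\theta v).$$
For each set $N$ in an open coordinate half-space, $\pi$ extends to an isomorphism $\widetilde{\mathcal B}_N\to\mathcal B_{N\cup-N}$. It has the following properties.

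- One has $\pi\circ\kappa=\pi$, and $\pi(\Theta(u))=\theta(u)$ for even $u\in\mathcal B_N$.
- It carries the state $1$ to the state $\Omega$.
- If $N$ has diameter $O(r)$, it carries the state $\sqrt\xi$ to $\xi$, up to a negligible error. Indeed, $\xi$ is pure and $\theta$-invariant, and it factorizes between $N$ and $-N$.

Proposition 2(i) with $f=-\infty$ gives a circuit $\mathsf G$ of range $O(r)$ with $\mathsf G1\approx\sqrt\xi$. The map $\kappa$ turns an adapted elementary gate into an adapted elementary gate for the antipodal cell. We may therefore choose the elementary gates in pairs $g,\kappa(g)$. Let $\overline{\mathsf G}$ be the circuit in $\mathcal B$ that has one gate $\pi(g)$ for each pair. Since $r\ll L$, light cones stay within a half-space, so that
$$\overline{\mathsf G}\,\pi(o)\,\overline{\mathsf G}^{\,*}=\pi(\mathsf G\,o\,\mathsf G^*) \tag{5}$$
for every $o$ with support of diameter $O(r)$.

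**Proposition 4.** *For a suitable corrugation, each member of the chain satisfies*
$$\overline{\mathsf G}\,\Omega\approx Z\,\Xi,\qquad|Z|=1 .$$
*Up to a negligible error, $Z$ is independent of the choice of adapted gates and is constant along the chain.*

**Proof.** Apply (5) to $o=i\gamma\tilde\gamma$. The expectation of the left-hand side in $\Xi$ is close to that of $\mathsf Go\mathsf G^*$ in $\sqrt\xi$, which is close to $1$. The commuting involutions $\pi(o)$ determine $\Omega$. Hence $\overline{\mathsf G}^{\,*}\Xi$ is close to a multiple of $\Omega$.

Let $\Xi,\Xi'$ be consecutive and related by (b). For some $i$, all boxes of the orbit satisfy $|y_i|\ge L/2n$. Let $N$ be the union of those with $y_i>0$. Since $\theta(w_K)=w_{-K}$, polar decomposition gives an even unitary $u\in\mathcal B_N$, a product over the boxes, with
$$\Xi'\approx u\,\theta(u)\,\Xi .$$

The state $\xi''=u\xi u^*$ is $O(r_n)$-invertible. We include it, for every consecutive pair, in the data for which the corrugation is chosen.

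Take gates for $\xi'$ that coincide with those for $\xi$ in all cells whose buffers miss $N\cup-N$. This is possible because adaptedness is a local property. Call the resulting circuit $\mathsf G'$. Let $\mathsf G''$ use the gates of $\mathsf G'$ near $N$ and those of $\mathsf G$ elsewhere. All its gates are adapted to $\xi''$, so
$$\mathsf G''1\approx\sqrt{\xi''}=u\,\Theta(u)\sqrt\xi\approx u\,\Theta(u)\,\mathsf G1 .$$

The unitary $O=\mathsf G''^*\,u\,\Theta(u)\,\mathsf G$ is supported within $O(r)$ of $N$, and $\langle1,O1\rangle\approx1$. Cancelling the gates outside the light cone of $N\cup-N$ gives
$$\overline{\mathsf G'}^{\,*}\,u\,\theta(u)\,\overline{\mathsf G}=\pi(O).$$
Therefore
$$\overline{Z'}\,Z\approx\langle\Omega,\pi(O)\Omega\rangle=\langle1,O1\rangle\approx1 .$$

The same argument with $u=1$ shows that replacing one pair of gates by another adapted pair does not change $Z$. This gives the independence of the gates. In case (a), the same gates are adapted to both states. $\square$

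## 5 The index theorem

In this section, the chain member under consideration starts from the restriction of an insulator $\omega$ to $\Lambda$. It is then quasi-free at every level. Signs written $\pm$ do not depend on $\omega$.

### 5.1 The phase factor as a local trace

Let $Q_d$ be the covariance at level $d$, and let $W$ be the cube $|x|\le L/2d$ in the original lattice. Set
$$t=\operatorname{Tr}(\chi_W\,iR\,Q_d),$$
where $\chi_W$ projects on all copies of the sites in $W$.

**Proposition 5.** $Z\approx\exp(\pm i\pi t/8)$.

**Proof.** *Step 1: $Z$ is determined by $\langle\Omega,\Xi\rangle$.* List the antipodal pairs of elementary gates in order. Let $X^{(s)}$ be the set of modes added by the first $s$ pairs. Let $\Xi_s$ be the vector obtained by applying the corresponding gates $\pi(g)$ to $\Omega$. By (5), applied to these partial circuits, $\pi$ carries the local restrictions of $\sqrt{\xi_{X^{(s)}}}$ to those of $\Xi_s$. In particular, $\langle\Xi_{s-1},\Xi_s\rangle$ is close to a value of $F$, which is real and at least $2^{-1/2}$.

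Let $A_s$ be the covariance of $\xi_{X^{(s)}}$. It anticommutes with $\theta$. The covariance $\mathsf P(A_s)$ has range $O(r)$ up to a negligible error, since the state is prepared by a circuit. It commutes with $\kappa$. On the fixed space $\{(v,\theta v)\}$ of $\kappa$ it acts as the involution
$$C_s=A_s-i\theta\sqrt{1-A_s^2}.$$
Here $C_0=-i\theta$ is the covariance of $\Omega$.

The quasi-free state with covariance $C_s$ has almost the same local restrictions as $\Xi_s$. The latter is determined by commuting local involutions, so the two states are close. Since $\{C_s,C_0\}\ge0$, the state $C_s$ is not orthogonal to $\Omega$. Let $\Psi_s$ be its unit vector with $\langle\Omega,\Psi_s\rangle>0$.

We show that the phase of $\langle\Psi_{s-1},\Psi_s\rangle$ is negligible. The modulus of this overlap is $|\det\frac12(C_{s-1}+C_s)|^{1/4}$. Its lower bound therefore gives a uniform gap for $C_{s-1}+C_s$. Together with $\{C_s,C_0\}\ge0$, this shows that all convex combinations $H$ of $C_{s-1},C_s,C_0$ are uniformly gapped.

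Along the edges of this triangle, $\mathsf Q=\operatorname{sgn}H$ follows minimizing geodesics, and parallel transport along these yields positive overlaps. So the phase in question is the integral of the Berry curvature over the triangle. The curvature is a constant multiple of $\operatorname{Tr}(\mathsf Q\,d\mathsf Q\wedge d\mathsf Q)$.

Let $\widetilde{\mathsf Q}$ be the sign of the corresponding combination of $\mathsf P(A_{s-1})$, $\mathsf P(A_s)$ and $1\otimes\sigma_2$. The matrix $1\otimes\sigma_1$ anticommutes with this combination and with $\kappa$, so the combination is gapped on both eigenspaces of $\kappa$. Then
$$\operatorname{Tr}(\mathsf Q\,d\mathsf Q\wedge d\mathsf Q)=\tfrac12\operatorname{Tr}\big((1+\kappa)\,\widetilde{\mathsf Q}\,d\widetilde{\mathsf Q}\wedge d\widetilde{\mathsf Q}\big).$$
The term without $\kappa$ vanishes by conjugation with $1\otimes\sigma_1$. The other term is negligible, because $\kappa$ moves every mode by at least $L/n$, while $\widetilde{\mathsf Q}$ and its derivatives decay on the scale $r$.

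By induction, $\Xi_s\approx\Psi_s$. For the last $s$, this says that $\overline Z$ is close to the phase of $\langle\Omega,\Xi\rangle$.

*Step 2: the overlap.* Let $A$ be the restriction of $Q_d$ to $X_n$. It commutes with $R$. Decompose the real one-particle space into planes on which $A=\sin\vartheta_k\cdot iR$, with $|\vartheta_k|\le\pi/2$. With $P_k$ the suitably oriented parity operator of the $k$-th plane,
$$\Xi=\prod_k\big(\cos\tfrac{\vartheta_k}2+P_k\sin\tfrac{\vartheta_k}2\big),\qquad\Omega=\prod_k\tfrac{1}{\sqrt2}(1\pm iP_k).$$
The phase of $\langle\Omega,\Xi\rangle$ is thus
$$\mp\tfrac12\sum_k\vartheta_k=\mp\tfrac14\operatorname{Tr}(iR\arcsin A).$$

The operators $A$ and $\sqrt{1-A^2}$ are blocks of the covariance of $\Xi$. By invertibility, they have range $O(r_n)$ up to a negligible error. The operator $\arcsin A$ is a smooth function of the unitary $A+i\sqrt{1-A^2}$, so its matrix elements beyond distance $\lambda r_n$ are negligible. As $R$ reflects $y_1,\dots,y_d$, only sites in $W$ contribute to the trace.

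On $W$ one has $y_n\ge L/2$. The two copies of a mode created by the last reflection are therefore far apart, and $\sqrt{1-A^2}\,\chi_W\approx0$. Since $|\arcsin s-\frac\pi2s|\le C\sqrt{1-s^2}$, the trace is close to $\frac\pi2t$. $\square$

### 5.2 The local trace as an index

Put all $2^d$ copies of a site back at its original position. The Hilbert space is then $\ell^2(\mathbb Z^d,\mathbb C^{2N})\otimes(\mathbb C^2)^{\otimes d}$. Introduce the anticommuting involutions
$$M_0=\sigma_3^{\otimes d},\qquad M_j=1^{\otimes(j-1)}\otimes\sigma_2\otimes\sigma_3^{\otimes(d-j)} .$$
The involution $iR$ is a fixed multiple of $S\,M_1\cdots M_d$.

Consider self-adjoint operators $H$ that commute with $R$, have $|H|$ between two positive constants, and have range $O(r)$ on $2W$ up to a negligible error. Put
$$t(H)=\operatorname{Tr}(\chi_W\,iR\,\operatorname{sgn}H).$$

Call a site *neutral* if, on the ball of radius $\lambda r$ around it, $H$ commutes up to a negligible error with a unitary of the fiber that anticommutes with $R$. Two kinds of such unitaries will occur:

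- $\sigma_3$ in the $j$-th factor, where $H$ does not couple the two copies of the $j$-th reflection;
- a unitary of $\mathbb C^{2N}$ anticommuting with $S$, where $H$ does not involve $Q$.

**Lemma 2.** *Up to negligible errors, $t(H)$ depends only on the restriction of $H$ to $2W$, and neutral sites do not contribute to it. It is constant along a path with polynomially bounded derivative, provided all sites within $\lambda r$ of $\partial W$ stay neutral.*

**Proof.** On the spectrum of $H$, the sign function is exponentially close to a polynomial of degree a small multiple of $\lambda$. This gives the first two claims.

For $\mathsf Q=\operatorname{sgn}H$ and $K=\frac12\dot{\mathsf Q}\mathsf Q$ one has $\dot{\mathsf Q}=[K,\mathsf Q]$. Hence the derivative of $t(H)$ is $\operatorname{Tr}(iR\,[\chi_W,K]\,\mathsf Q)$. The diagonal entries of $[\chi_W,K]\mathsf Q$ are negligible away from $\partial W$. Near $\partial W$, they almost commute with a unitary that anticommutes with $R$. $\square$

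**Proposition 6.** $t\approx\pm\,2^{(3-d)/2}\operatorname{Ind}(\omega)$.

**Proof.** By (1), $Q$ has range $\lambda$ on every cube of polynomial size, up to a negligible error. Let $\mu=(\mu_0,\dots,\mu_d)$ be a bounded function with $|\mu|$ bounded below, and with $\mu_0\ge0$ supported in such a cube. Suppose that $\sqrt{\mu_0},\mu_1,\dots,\mu_d$ have Lipschitz constant $O(1/r)$. Then
$$H(\mu)=\sqrt{\mu_0}\,Q\sqrt{\mu_0}\;M_0+\sum_{j=1}^d\mu_jM_j$$
is gapped, because $H(\mu)^2=|\mu|^2+o(1)$.

Fix a function $g=\cos^2\phi$ that rises from $0$ on $(-\infty,0]$ to $1$ on $[r,\infty)$, with $\phi$ of Lipschitz constant $O(1/r)$. Call $\mu$ a *standard corner* if on $2W$
$$\mu_0=\prod_jg(x_j),\qquad\mu_j=1-g(x_j).$$

*Step 1: $t\approx t(H(\mu))$ for a standard corner.* For functions $0\le g_j\le1$, with $g_1$ supported in $\Lambda$, define
$$Q^{(0)}=Q,\qquad Q^{(j)}=\mathsf P\big(g_jQ^{(j-1)}g_j\big).$$
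Let first $g_j$ be the indicator function of the sites retained by $X_j$. Then $Q^{(d)}$ is the direct sum of $Q_d$ and on-site terms on the discarded sites. These terms act trivially on $\mathbb C^{2N}$ and do not contribute to $t$, as $\operatorname{Tr}S=0$.

Deform $g_j$ linearly to $\sqrt{g(x_j)}$. For $j=1$, multiply the latter by a slowly varying cutoff that equals $1$ for $|x|\le3L$ and is supported in $\Lambda$. This gives a norm continuous path of involutions $Q^{(d)}$.

To apply Lemma 2, approximate this path as follows. Let $p$ be a fixed polynomial close to $\sqrt{1-s}$ on $[0,1]$. Let $c_j$ vanish on $\{x\in3W:x_j>Cr\}$ and equal $1$ elsewhere. Set $H_0=Q$ and
$$H_j=A\otimes\sigma_3+c_j\,p(A^2)\,c_j\otimes\sigma_2,\qquad A=g_jH_{j-1}g_j .$$
For large $C$, the operator $1-A^2$ is small on the zero set of $c_j$. So $\|H_d-Q^{(d)}\|$ is small along the whole path. The operator $H_d$ has range $O(r)$. Sites near $\partial W$ are neutral, of the first kind if some $x_j$ is large and positive, and of the second kind if some $x_j$ is large and negative.

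At the initial point, $Q^{(d)}$ has the same range and neutrality properties, by invertibility at level $d$. At the end point, $Q^{(d)}$ is close in norm to $H(\mu)$ with
$$\mu_0=\prod_jg_j^2,\qquad\mu_j=\sqrt{1-g_j^4}\;\prod_{i>j}g_i^2 .$$
Straight line homotopies at both ends are thus covered by Lemma 2. Finally, deform $\mu_j$ linearly to $1-g_j^2$. All components are non-negative, so $|\mu|$ stays bounded below.

*Step 2: the corners of a cube.* By Lemma 2, the trace of a standard corner is unchanged when the corner and the window $W$ are moved together by an orientation preserving rigid motion.

The matrices $M_0,\dots,M_d$ generate a full matrix algebra, since their number is even. Exchanging $M_1$ with $M_2$, or changing the sign of one $M_j$ with $j\geq 1$, is therefore implemented by a unitary that reverses $R$. Hence the trace changes sign when the orientation of the corner is reversed, and also when the sign of one $\mu_j$ is changed.

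Now take
$$\mu_0=\prod_jg(L-|x_j|),\qquad\mu_j=\operatorname{sgn}(x_j)\,\big(1-g(L-|x_j|)\big).$$
At each of the $2^d$ corners of this cube, the signs of the $\mu_j$ compensate for the change of orientation, so each corner contributes $-t$. All sites away from the corners are neutral. Thus
$$\operatorname{Tr}\big(iR\,\operatorname{sgn}H(\mu)\big)\approx-2^d\,t ,$$
where the trace is taken over the cube.

The space $(\mathbb C^2)^{\otimes d}$ consists of $2^{(d-1)/2}$ copies of the irreducible module on which $M_0=\sigma_1\otimes1$ and $M_j=\sigma_3\otimes\Gamma_j$. In each copy, the restrictions of $H(\mu)$ to the two eigenspaces of $iR$ are unitarily equivalent to $\mathsf L$ and $-\mathsf L$, where
$$\mathsf L=\begin{pmatrix}D'&U_\mu\\U_\mu^*&-D'\end{pmatrix},\qquad D'=\sum_j\mu_j\Gamma_j,\qquad U_\mu=\sqrt{\mu_0}\,U\sqrt{\mu_0}.$$
Therefore
$$2^d\,t\approx\pm\,2^{(d+1)/2}\operatorname{Sig}(\mathsf L). \tag{6}$$

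*Step 3: the signature.* The matrix $\mathsf L$ is a version of the spectral localizer of Loring and Schulz-Baldes [LS]. We check that $\frac12\operatorname{Sig}(\mathsf L)=\pm\operatorname{Ind}(\omega)$ under the weaker hypothesis (1).

Deform $D'$ linearly to $D(D^2+L^2)^{-1/2}$. This keeps $\mathsf L$ invertible. By (1) and the Schur test, the commutator $[D',U]$ is now compact and has norm $o(1)$.

The half-signature is the spectral flow as the off-diagonal entry moves from $0$ to $U_\mu$. The operator is Fredholm for all off-diagonal entries in the convex hull of $0,U_\mu,U$. It is invertible on the segment from $U_\mu$ to $U$. After conjugation with $\operatorname{diag}(1,U)$, we are left with the spectral flow of
$$s\in[0,1]\mapsto\begin{pmatrix}D'&s\\s&-D''\end{pmatrix},\qquad D''=UD'U^* .$$

Let $D''$ move linearly to $D'$. The resulting square of Fredholm operators is invertible for $s=1$ and for $D''=D'$. Up to a sign, the spectral flow is therefore that from $D'$ to $UD'U^*$, which is $\pm\operatorname{Ind}(EUE+1-E)$ by [Ph]. Inserting this in (6) proves the claim. $\square$

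### 5.3 Proof of Theorem 1(i)

Atomic insulators have index $0$, so we may assume that the stacking has been carried out. Take the circuit of Definition 2 for a cube containing $\Lambda$, and discard the gates not supported in $\Lambda$. Apply the remaining gates one at a time to $\omega_0|_\Lambda$. Append $\omega_1|_\Lambda$ to the resulting sequence; it agrees on $Y_0$ with the preceding state, up to a negligible error.

By Appendix A, both insulators are $O(\lambda)$-invertible on $Y_0$. The same then holds for all intermediate states. So this sequence is a chain of level $0$.

Apply Proposition 3 $n$ times and then Proposition 4. The two ends of the chain have the same $Z$, up to a negligible error. By Propositions 5 and 6, they satisfy
$$Z\approx\exp\Big(\pm\frac{2\pi i\,\operatorname{Ind}(\omega_k)}{2^{(d+5)/2}}\Big),\qquad k=0,1,$$
with the same sign. Letting $\lambda\to\infty$ proves the congruence. $\square$

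## 6 Stacks that become trivial

Let $\alpha_0,\dots,\alpha_d$ be anticommuting self-adjoint involutions on $\mathbb C^{2N}$ that commute with $G$. Suppose that $\alpha_0$ is imaginary and the others are real, and put $S=i\alpha_0\cdots\alpha_d$. The Wilson–Dirac Hamiltonian
$$H^m(k)=\sum_{j=1}^d\sin k_j\,\alpha_j+\Big(m+\sum_{j=1}^d(1-\cos k_j)\Big)\alpha_0$$
is connected to an atomic one for $m=1$. For $m=-1$ it has index $\pm2N/2^{(d+1)/2}$. The elementary Dirac insulator is the ground state of $H^{-1}$ on the smallest such module. Every other such module gives a stack of elementary ones.

The following proof implements the fluctuating mass terms of [YX, MFM] with Ising spins.

**Proof of Theorem 1(ii).** Add imaginary self-adjoint involutions $\beta_0,\dots,\beta_d$ that anticommute with each other and with all $\alpha_j$. The real Clifford algebra generated by $\alpha_1,\dots,\alpha_d,i\alpha_0,i\beta_0,\dots,i\beta_d$ is $M_{2^d}(\mathbb H)$. Its irreducible module has real dimension $2^{d+2}$ and carries a commuting action of $SU(2)$. On it, $H^{-1}$ has index $\pm2^{(d+3)/2}$. It therefore suffices to trivialize two copies of this model while preserving $T$ and $SU(2)$.

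Take the barycentric subdivision of a cubic lattice with large period. Color its vertices $v$ by the dimension $a(v)\in\{0,\dots,d\}$ of the corresponding face, and let $\phi_v$ be the piecewise linear hat functions. For a configuration of spins $s_v=\pm1$, set
$$H_t(s)=H^{1-2t}+\sin(\pi t)\sum_vs_v\,\phi_v\,\beta_{a(v)},\qquad t\in[0,1].$$
The added mass varies slowly and anticommutes with the $\alpha_j$. The square of the last sum is at least $1/(d+1)$. Hence $H_t(s)$ is gapped uniformly in $t$ and $s$. The $\beta_a$ commute with $S$, so $SH_t(s)S^{-1}=-H_t(-s)$.

Let $\mathsf Q_t=\operatorname{sgn}H_t(s)$. The generator $\frac12\dot{\mathsf Q}_t\mathsf Q_t$ decays exponentially, and its dependence on distant spins is exponentially small. On a large torus, its second quantization generates unitaries $u_s$ with $Tu_sT^{-1}=u_{-s}$ and
$$u_s\psi_0=e^{i\vartheta(s)}\psi_1 .$$
Here $\psi_0,\psi_1$ are the ground states of $H^1$ and $H^{-1}$. They do not depend on $s$ and are $T$-invariant up to a phase. It follows that $\vartheta(s)+\vartheta(-s)$ is independent of $s$.

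The controlled unitary
$$\sum_s|s\rangle\langle s|\otimes u_s\otimes u_{-s}$$
therefore maps $\psi_0\otimes\psi_0$ to $\psi_1\otimes\psi_1$, and leaves the spins in the product state $\bigotimes_v(|+\rangle+|-\rangle)/\sqrt2$. Expand its generator in terms depending on the spins in growing balls. This exhibits it as a symmetric evolution, with $T$ flipping the spins. The bounds are uniform in the size of the torus, so the statement passes to the infinite lattice.

It remains to realize the spins by fermions. On an auxiliary site carrying the same module, let $|\pm\rangle$ be the ground states of $\pm\beta_0$. They are $SU(2)$ singlets and are exchanged by $T$. Each term of the interaction is set to zero on the orthogonal complement of these states. The vector $|+\rangle+|-\rangle$ and the ground state of $\alpha_0$ are $T$-invariant singlets of equal parity. A real rotation in the plane they span is a symmetric on-site evolution connecting them. $\square$

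## Appendix A: Approximation by circuits

The following construction is standard; compare [HHKL].

**Symmetric evolutions.** Tile a large cube by cells of side $\lambda$, with $2^d$ colors as in Section 3.3. Discard the terms of the interaction with diameter greater than $\lambda/10$; their total norm is negligible. Assign each remaining term to a cell of the least color that it meets. Let $u_k(t)$ be the evolution generated by the terms of color at most $k$.

The unitary $u_{k-1}^*u_k$ is generated by the terms of color $k$, conjugated by $u_{k-1}(t)$. By the Lieb–Robinson bound [NSY], each such term is negligibly close to its conditional expectation onto the $\lambda/3$-neighborhood of its cell. These neighborhoods are disjoint, and the conditional expectations commute with $T$. So $u_{k-1}^*u_k$ is close to one layer of $T$-invariant gates. The product of the $2^d$ layers approximates the evolution on a smaller cube, as required by Definition 2.

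**Insulators are invertible.** Stack an insulator with the quasi-free state of covariance $-Q$. The orthogonal operator $\exp(\frac\pi4\,iQ\otimes\sigma_1)$ rotates the joint covariance $Q\otimes\sigma_3$ into $\pm1\otimes\sigma_2$, which is a product state.

By (1), on any cube of polynomial size the generator has range $\lambda^{1/2}$, up to a negligible error. The generator and its truncations to the colors at most $k$ have bounded norm. The Dyson series therefore gives the propagation estimate needed in the preceding paragraph, now at the one-particle level. We obtain an orthogonal circuit with gates of diameter $O(\lambda)$. Its second quantization maps the stacked state to the product state on $|x|\le4L$, up to a negligible error. This verifies Definition 3 on $Y_0$ with $\ell=O(\lambda)$.
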